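\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\srb}{\mu_{\mathrm{srb}}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title[Dimension of non-linear self-conformal measures]{Dimension of non-linear self-conformal measures and baker-like skew-products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider iterated function systems on an interval, without a common fixed point, whose maps are algebraic functions with arbitrary real coefficients. Examples are polynomials and M\"obius maps. We prove that every self-conformal measure of such a system has dimension $\min\{1,h/\chi\}$, where $h$ is the random walk entropy and $\chi$ the Lyapunov exponent. No separation is assumed, so this proves the exact overlaps conjecture for these systems. The argument also gives the dimension of the Furstenberg measure of every finitely supported, non-elementary random walk on $SL_2(\R)$, and that of the \textsc{srb}-measure of non-linear baker-like skew-products of $\beta$-transformations.
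\end{abstract}

\maketitle

\section{Introduction}

Alexander and Yorke \cite{AY} found that the dimension of the \textsc{srb}-measure of a simple map of the square can depend on the arithmetic of a parameter. Their fat baker's transformations belong to the family
\begin{equation}\label{eq:map}
T(x,y)=\begin{cases}(\varphi_0(x),\beta y)&\text{if } y<1/\beta,\\ (\varphi_1(x),\beta y-1)&\text{if } y\ge 1/\beta,\end{cases}
\end{equation}
where $1<\beta\le2$ and $\varphi_0,\varphi_1$ are contractions of $[0,1]$. They took $\beta=2$, $\varphi_0(x)=\lambda x$ and $\varphi_1(x)=\lambda x+1-\lambda$ with $\lambda>\frac12$. The dimension is then less than two if $1/\lambda$ is a Pisot number, while Solomyak \cite{So} showed by transversality that this happens only for a null set of $\lambda$. F\"arm and Persson \cite{FP} kept the affine maps and let $\beta$ vary. They proved a transversality lemma which gives the dimension for almost every $\lambda$ in an interval depending on $\beta$.

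Transversality says nothing about a given parameter. The exact overlaps conjecture, which goes back to Simon \cite{Si}, predicts that the dimension can drop only if two different compositions of the contractions coincide. Hochman \cite{H} proved this for affine maps whose compositions are exponentially separated. Further affine cases were treated by Varj\'u \cite{V}, Rapaport \cite{R1} and Wu \cite{W}, and it was shown in \cite{Ba,BK} that exponential separation can fail without exact overlaps. In 2026 the conjecture was settled for affine maps of the line by OpenAI \cite{O} and, independently, by Kittle and Kogler \cite{KK}. Rapaport \cite{R3} has since proved a version for diagonal self-affine sets.

Less is known for non-linear maps. Simon, Solomyak and Urba\'nski \cite{SSU} treated almost every member of a transversal family. Hochman and Solomyak \cite{HS} proved the dimension formula for Furstenberg measures of $SL_2(\R)$, and Rapaport \cite{R2} proved it for analytic contractions. These two results are the closest to ours, and both assume exponential separation. That condition is hard to check for a given system. For polynomial maps it is not evident even when the coefficients are rational.

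In this paper we remove the separation assumption for all algebraic contractions and for all finitely supported Furstenberg measures. As a consequence we obtain the dimension of the \textsc{srb}-measure of \eqref{eq:map} for every $\beta$, when the contractions are algebraic, have no exact overlaps and cannot be linearised simultaneously.

Having no random parameter, we find the randomness in the coding. We cut the coding into hidden blocks, separated by revealed blocks that are longer by a large constant factor. By non-linearity, the derivative of a revealed block is spread over exponentially many values. The difference between two hidden blocks, however small, is rescaled by this random factor. This lets us recover nearly all the entropy of the hidden blocks from the coded point. On the other hand, if the dimension is less than one, then revealing a proportion of the letters removes the same proportion of the dimension. The formula follows by comparing these two statements.

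The second statement is proved with Hochman's inverse theorem, along the lines of \cite{H,BHR}. Conditioning on part of the coding goes back to \cite{GSSY}. Non-linearity as a source of randomness is familiar from \cite{HSh} and from Dolgopyat's method \cite{ARW,BS}. The main new step is the first statement, Proposition~\ref{pro:decode}.

Section~\ref{sec:measures} contains the setting and Section~\ref{sec:entropy} the facts about entropy that we need. The results are stated in Section~\ref{sec:results}. The estimate that replaces transversality is in Section~\ref{sec:nonlinear}, and the theorems are proved in Section~\ref{sec:proofs}.

\section{Self-conformal measures}\label{sec:measures}

Logarithms are to base 2. Let $I=[0,1]$, let $\|\cdot\|$ be the supremum norm on $I$, and let $\Omega=\{z\in\C:\dist(z,I)<\rho\}$ for some $\rho>0$. A \emph{system} is a finite or countable family of holomorphic functions $\varphi_a$ on $\Omega$, which map $I$ into $I$ and have no common fixed point in $I$, together with a positive probability vector $p=(p_a)$ of finite entropy $H(p)$. We require that, for some $0<c\le1$ and $\eps_0>0$,
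\[
0<|\varphi_a'|\le 2^{-c}\text{ on }\Omega,\qquad \sup_a\sup_\Omega\Bigl|\frac{\varphi_a''}{\varphi_a'}\Bigr|<\infty,\qquad \sum_a p_a\|\varphi_a'\|^{-\eps_0}<\infty .
\]
Then $\varphi_a(\Omega)\subset\Omega$. For finitely many analytic maps with $0<|\varphi_a'|<1$ on $I$, the three requirements hold when $\rho$ is small. Constants implied by $O(\cdot)$ and $\asymp$ depend only on the system.

For a word $u=a_1\cdots a_k$ we put $\varphi_u=\varphi_{a_1}\circ\dots\circ\varphi_{a_k}$, $p_u=p_{a_1}\cdots p_{a_k}$, $\ell(u)=-\log\|\varphi_u'\|$ and $N_u=\varphi_u''/\varphi_u'$. The chain rule gives
\begin{equation}\label{eq:cocycle}
N_{uv}=N_v+(N_u\circ\varphi_v)\,\varphi_v'.
\end{equation}
So the $N_u$ are uniformly bounded on $\Omega$, and the $N_u'$ on $I$. It follows that
\[
|\varphi_u'|\asymp2^{-\ell(u)}\text{ on }I,\qquad 0\le \ell(uv)-\ell(u)-\ell(v)\le O(1),\qquad \ell(u)\ge c|u|.
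\]

Let $\omega=\omega_1\omega_2\cdots$ be a sequence of independent letters with law $p$. We write $\omega|k$ for its first $k$ letters and $\sigma$ for the shift. The \emph{self-conformal measure} $\nu$ is the law of $x=x(\omega)=\lim_k\varphi_{\omega|k}(0)$. The Lyapunov exponent and the random walk entropy are
\[
\chi=-\E\log|\varphi_{\omega_1}'(x(\sigma\omega))|,\qquad h=\lim_{n\to\infty}\frac1nH(\varphi_{\omega|n})=\inf_n\frac1nH(\varphi_{\omega|n}).
\]
The system has \emph{no exact overlaps} if $u\mapsto\varphi_u$ is injective, and then $h=H(p)$. We have $\ell(\omega|k)/k\to\chi$ almost surely and $\E\,\ell(\omega|k)=\chi k+O(1)$. By Chernoff's bound there is an integer $C_1$ with
\begin{equation}\label{eq:ld}
\Prob\bigl(\ell(\omega|k)>C_1k\bigr)\le2^{-k}\qquad(k\ge1).
\end{equation}
Given $t\ge0$ and $r\ge1$, let $k$ be the least multiple of $r$ with $\ell(\omega|k)\ge t$. Since the numbers $\ell(\omega|jr)$ are $cr$-separated,
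\begin{equation}\label{eq:overshoot}
\E\bigl(\ell(\omega|k)-t\bigr)\le\sum_{i\ge0}\E\bigl(\ell(\omega|r)+O(1)-icr\bigr)^+=O(r).
\end{equation}

A system is \emph{linearisable} if a single analytic diffeomorphism of $I$ onto an interval conjugates every $\varphi_a$ to an affine map. It is \emph{tame} if there is a constant $C_0$ and, for infinitely many $n$, a set $\cU_n$ of at most $2^{C_0n}$ maps $\varphi_u$ with $|u|=n$, with the following two properties. First, $\Prob(\varphi_{\omega|n}\in\cU_n)\to1$. Second, if $f$ is the difference of two distinct maps in $\cU_n$, then there is a non-empty set $Z_f\subset\R$ of at most $2^{C_0n}$ points with
\begin{equation}\label{eq:tame}
|f'(z)|\dist(z,Z_f)\le2^{C_0n}|f(z)|\qquad(z\in I).
\end{equation}
Note that \eqref{eq:tame} puts no lower bound on the size of $f$.

We call $\varphi$ \emph{algebraic} if $P(z,\varphi(z))=0$ for some non-zero polynomial $P$. The coefficients of $P$ are arbitrary and may be transcendental.

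\begin{lemma}\label{lem:tame}
Let $\Psi$ be a finite set consisting either of M\"obius maps or of non-constant algebraic holomorphic maps $\Omega\to\Omega$. If each $\varphi_a$ is a composition of $k_a$ maps from $\Psi$, and $\sum p_ak_a<\infty$, then the system is tame.
\end{lemma}

\begin{proof}
Put $k=\lceil2n\sum p_ak_a\rceil$. Let $\cU_n$ consist of those $\varphi_u$, $|u|=n$, that are compositions of at most $k$ maps from $\Psi$. The first property follows from the law of large numbers.

Let $f=g-\tilde g$ with distinct $g,\tilde g\in\cU_n$, and let $d$ bound the degrees of the irreducible polynomials defining the maps in $\Psi$. The partial compositions leading from $z$ to $g$ and from $z$ to $\tilde g$ form a chain of at most $2k+1$ non-constant functions. Each is algebraic of degree at most $d$ over each of its neighbours. So the field that they generate has degree at most $d^{2k}$ over both $\C(g)$ and $\C(\tilde g)$, and $f$ has at most $V=2d^{2k}$ poles on the compact Riemann surface of this field. Hence $f$ is a non-zero constant or takes each value at most $V$ times in $\Omega$.

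Let $Z_f$ consist of $0$ and the real parts of the zeros of $f$ in $\Omega$. For $z\in I\setminus Z_f$, there is a holomorphic branch of $\ln f$ on the disc about $z$ of radius $\rho'=\min\{\rho,\dist(z,Z_f)\}$. By Bloch's theorem, its image contains a disc of radius $\asymp\rho'|f'(z)/f(z)|$. That disc cannot contain $V+1$ points congruent modulo $2\pi i$, so its radius is at most $\pi V$. Since $\dist(z,Z_f)\le1$, this proves \eqref{eq:tame}.
\end{proof}

\section{Entropy}\label{sec:entropy}

For a real random variable $X$, integers $s\le t$ and a $\sigma$-algebra $\mathcal G$, we write
\[
[X]_t=\lfloor2^tX\rfloor,\qquad H_{s,t}(X\mid\mathcal G)=H\bigl([X]_t\bigm|[X]_s,\mathcal G\bigr).
\]
This quantity is at most $t-s$, is additive over consecutive windows $[s,t]$, and decreases when $\mathcal G$ is enlarged. If two variables determine each other up to $O(1)$ possibilities, then exchanging them changes entropies by $O(1)$. In particular, applying to $X$ a $\mathcal G$-measurable map with derivative of size $\asymp2^{-j}$ shifts the window by $j$, with an error $O(1)$.

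We use the inverse theorem in the following form. It is obtained from \cite[Theorem~2.7]{H} by averaging over the components at each level.

\begin{theorem}[Hochman \cite{H}]\label{the:hochman}
For every $\eps>0$ and $k\ge1$ there is a $\delta>0$ such that the following holds for all large $m$. Let $X$ and $Y$ be independent with values in $[0,1]$, and suppose that $H([X+Y]_m)<H([X]_m)+\delta m$. Then all but $\eps m$ of the integers $1\le i\le m$ satisfy
\[
H_{i,i+k}(X)\ge(1-\eps)k\qquad\text{or}\qquad H_{i,i+k}(Y)\le\eps k .
\]
\end{theorem}

\begin{lemma}\label{lem:alpha}
The limit $\alpha=\lim_{L\to\infty}\frac1LH([x]_L)$ exists, and $H_{t,t+m}(x)\le\alpha m+O(1)$ for all integers $t$ and $m\ge1$.
\end{lemma}

\begin{proof}
For $s\ge0$, condition on the shortest prefix $u$ of $\omega$ with $\ell(u)\ge s$. Then $x=\varphi_u(x')$, where $x'$ has law $\nu$. By \eqref{eq:overshoot} with $r=1$,
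\[
H_{t+s,t+s+m}(x)\ge H_{t,t+m}(x)-\E(\ell(u)-s)-O(1)\ge H_{t,t+m}(x)-O(1).
\]
Summing over $s=0,m,2m,\dots$ gives
\[
H_{t,t+m}(x)\le m\liminf_{L\to\infty}\tfrac1LH([x]_L)+O(1).
\]
The case $t=0$, $m\to\infty$ shows that the limit exists.
\end{proof}

\begin{lemma}\label{lem:growth}
Suppose that $\alpha<1$. For every $\eps>0$ there is a $\delta>0$ such that the following holds for all large $m$. Let $F$ be a non-constant affine function of some $\varphi_u$, with $\|F'\|\le1$. Let $Y\in[0,1]$ be independent of $x$, with $H([Y]_m)\ge\eps m$. Then
\[
H([Y+F(x)]_m)\ge H([F(x)]_m)+\delta m .
\]
\end{lemma}

\begin{proof}
Translating $F$ changes these entropies by $O(1)$, so we may assume that $F(I)\subset I$. By Lemma~\ref{lem:alpha}, $H_{i,i+k}(F(x))\le\alpha k+O(1)$ for all $i$. Apply Theorem~\ref{the:hochman} with $\eps'=\min\{\eps/3,(1-\alpha)/2\}$, and with $k$ so large that the first alternative never occurs. If the conclusion of the lemma fails, then
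\[
kH([Y]_m)\le\sum_{i=1}^mH_{i,i+k}(Y)+O(k^2)\le2\eps'km+O(k^2),
\]
which is impossible for large $m$.
\end{proof}

A measure is \emph{exact dimensional} if its local dimension exists and is almost everywhere equal to a constant, denoted by $\dim$. This property passes to absolutely continuous measures, with the same constant. If $\nu$ is exact dimensional, then $\dim\nu=\alpha$. Feng and Hu \cite{FH} proved that for a finite system, the image under $\omega\mapsto x(\omega)$ of any ergodic shift-invariant measure is exact dimensional.

\section{Results}\label{sec:results}

The first theorem is the exact overlaps conjecture for algebraic maps, in the strong form that allows exact overlaps.

\begin{theorem}\label{the:ifs}
For every finite system of algebraic maps,
\[
\dim\nu=\min\{1,h/\chi\}.
\]
If there are no exact overlaps, then the attractor has Hausdorff dimension $\min\{1,s\}$, where $s$ is defined by $\lim_n\frac1n\log\sum_{|u|=n}\|\varphi_u'\|^s=0$.
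\end{theorem}

For linearisable systems the formula is the theorem of \cite{O,KK}, which we quote. All other cases are proved here, without using that theorem.

The next theorem removes the Diophantine hypothesis from the main result of \cite{HS}. The matrices are not assumed to contract a common interval.

\begin{theorem}\label{the:furstenberg}
Let $g_1,g_2,\dots$ be independent with a common finitely supported law on $SL_2(\R)$. Assume that the group generated by the support is unbounded and leaves no finite subset of the projective line invariant. Put $G_m=g_1\cdots g_m$, $h_1=\lim\frac1mH(G_m)$ and $\chi_1=\lim\frac1m\E\log\|G_m\|$. Then the stationary measure $\nu_1$ on the projective line satisfies
\[
\dim\nu_1=\min\Bigl\{1,\frac{h_1}{2\chi_1}\Bigr\}.
\]
\end{theorem}

We now turn to the map \eqref{eq:map} on $I\times[0,1)$. Its \textsc{srb}-measure $\srb$ is the unique invariant probability measure whose second marginal is the absolutely continuous invariant measure of $y\mapsto\beta y\bmod1$.

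\begin{theorem}\label{the:srb}
Let $1<\beta\le2$. Suppose that $\varphi_0,\varphi_1$ are algebraic and form a system which is not linearisable and has no exact overlaps. Then $\srb$ is exact dimensional and
\begin{equation}\label{eq:srb}
\dim\srb=1+\min\Bigl\{1,\frac{\log\beta}{\chi_s}\Bigr\},\qquad \chi_s=-\int\log|\varphi_{\lfloor\beta y\rfloor}'(x)|\,\mathrm d\srb .
\end{equation}
\end{theorem}

Adding a quadratic term to the maps of \cite{AY,FP} gives a family with no exceptional parameters at all.

\begin{corollary}\label{cor:quadratic}
Let $\varphi_0(x)=\lambda x$ and $\varphi_1(x)=\lambda x+1-\lambda+\tau x(1-x)$. Then \eqref{eq:srb} holds for all $1<\beta\le2$, $0<\lambda<1$ and $0<\tau<\min\{\lambda,1-\lambda\}$. In particular, $\dim\srb=2$ whenever $\beta(\lambda-\tau)\ge1$.
\end{corollary}

All these results are deduced from the following theorem.

\begin{theorem}\label{the:main}
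If a system is tame and not linearisable, then $\alpha=\min\{1,h/\chi\}$.
\end{theorem}

We do not know whether every finite analytic system is tame, so the conjecture remains open in that generality. Theorem~\ref{the:main} does, however, improve on \cite{R2} for such systems.

\begin{remark}
Suppose that a system is finite and that, for infinitely many $n$, every non-zero $f=\varphi_u-\varphi_v$ with $|u|=|v|=n$ satisfies $\|f\|\ge2^{-V_n}$, where $1\le V_n\le2^{O(n)}$. By Jensen's formula, $f$ has $O(V_n)$ zeros $z_j$ in a fixed neighbourhood of $I$. The Borel--Carath\'eodory inequality gives $f'(z)/f(z)=\sum_j(z-z_j)^{-1}+O(V_n)$ on $I$. Hence the system is tame, and doubly exponential separation suffices for the dimension formula.
\end{remark}

\section{Non-linearity}\label{sec:nonlinear}

In this section the system is assumed not to be linearisable.

\begin{lemma}\label{lem:frostman}
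There is a $\gamma\in(0,1]$ such that if $1\le s\le k$ and $J$ is an interval with $|J|\le2^{-s}$, then for every word $u$ and every $z\in I$,
\[
\Prob\bigl(\varphi_{\omega|k}(I)\cap J\ne\emptyset\bigr)=O(2^{-\gamma s}),\qquad \Prob\bigl(N_{u(\omega|k)}(z)\in J\bigr)=O(2^{-\gamma s}).
\]
\end{lemma}

\begin{proof}
We begin with the second estimate. By \eqref{eq:cocycle}, $|N_{uw}-N_w|=O(2^{-c|w|})$ on $\Omega$. So every left-infinite word $\boldsymbol u$ defines a holomorphic function $N_{\boldsymbol u}$, and \eqref{eq:cocycle} extends to such words. Let $Z$ be the set of points of $I$ at which all the $N_{\boldsymbol u}$ agree.

If $Z$ is infinite, then all $N_{\boldsymbol u}$ are equal to one function $N$, and $N=N_a+(N\circ\varphi_a)\varphi_a'$ for all $a$. If $\psi''/\psi'=N$, then every $\psi\circ\varphi_a$ is an affine function of $\psi$, so the system is linearisable. Hence $Z$ is finite. By \eqref{eq:cocycle}, each $\varphi_a$ maps $Z$ into $Z$. As the maps are injective contractions without a common fixed point, $Z$ is empty.

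By compactness there are $c'>0$ and a finite set $\mathcal W$ of words of a common length $e$ with the following property. For every $z\in I$ there are $w,w'\in\mathcal W$ such that $|N_{uw}(z)-N_{u'w'}(z)|\ge c'$ for all words $u,u'$.

We may assume that $s$ is large. Call a word $v$ \emph{live} if $N_{u'v}(z)\in J$ for some word $u'$. Suppose that $\ell(v)\le s/2$, and choose $w,w'$ for the point $\varphi_v(z)$. Since $c'|\varphi_v'(z)|>|J|$, it follows from \eqref{eq:cocycle} that $wv$ and $w'v$ are not both live. Now read $\omega|k$ from the right, in $j=\lfloor s/(2C_1e)\rfloor$ blocks of length $e$. If $N_{u(\omega|k)}(z)\in J$, then all its suffixes are live. By \eqref{eq:ld}, the probability of this is at most
\[
\bigl(1-\min_{w\in\mathcal W}p_w\bigr)^j+2^{-je}.
\]

For the first estimate, take words $w,w'$ of equal length with $\varphi_w(I)\cap\varphi_{w'}(I)=\emptyset$. They exist because two of the maps have different fixed points. If $\ell(v)\le s/2$ and $s$ is large, then $J$ cannot meet both $\varphi_{vw}(I)$ and $\varphi_{vw'}(I)$. The same argument applies, reading $\omega|k$ from the left.
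\end{proof}

The next lemma takes the place of transversality.

\begin{lemma}\label{lem:spread}
There is a $\kappa>0$ such that the following holds for all large $q$. Let $B$ be a random word of $q$ independent letters with law $p$. For every word $A$, every $y\in I$ and every interval $J$ with $|J|\le2^{-cq/4}$,
\[
\Prob\bigl(\log|\varphi_{AB}'(y)|\in J\bigr)\le2^{-\kappa q}.
\]
\end{lemma}

\begin{proof}
Write $B=vw$, where both words have length at least $q/3$, and put $z=\varphi_w(y)$. Then $\log|\varphi_{AB}'(y)|=\log|\varphi_{Av}'(z)|+\log|\varphi_w'(y)|$. Let $\tilde v$ be an independent copy of $v$, and put $\Delta=\log|\varphi_{Av}'|-\log|\varphi_{A\tilde v}'|$. By the Cauchy--Schwarz inequality in $w$, the square of the probability in the lemma is at most $\Prob(|\Delta(z)|\le|J|)$.

Let $\theta=2^{-\gamma cq/16}$. Since $\Delta'=(N_{Av}-N_{A\tilde v})/\ln2$, the second estimate of Lemma~\ref{lem:frostman}, applied with $w$ and $\tilde v$ fixed, gives $\Prob(|\Delta'(z)|\le\theta)=O(\theta^\gamma)$.

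Now fix $v$ and $\tilde v$. Since $\Delta''=O(1)$, we can cut $I$ into $O(1/\theta)$ intervals on each of which $\Delta'$ varies by at most $\theta/2$. So the set where $|\Delta|\le|J|$ and $|\Delta'|>\theta$ is covered by $O(1/\theta)$ intervals of length $O(|J|/\theta)\le2^{-cq/8}$. By the first estimate of Lemma~\ref{lem:frostman}, $z$ lies in this set with probability $O(\theta^{-1}2^{-\gamma cq/8})=O(\theta)$.
\end{proof}

\section{Proofs}\label{sec:proofs}

We first describe the hidden and revealed blocks, and prove the two propositions on which Theorem~\ref{the:main} rests.

Given positive integers $K$ and $n$, put $q=Kn$ and $r=n+3q$. Cut $\omega$ into \emph{periods} of $r$ letters. The first $n$ letters of each period are \emph{hidden} and the others are \emph{revealed}. Let $\cR$ be the $\sigma$-algebra generated by all revealed letters. Let $U_i$ be the map obtained by composing the hidden letters of period $i$, and put $U=U_1$. Implied constants do not depend on $K$ or $n$.

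\begin{lemma}\label{lem:window}
For all integers $t$ and $m\ge1$, $H_{t,t+m}(x\mid\cR)=O(n+nm/q)$.
\end{lemma}

\begin{proof}
For $s\ge0$, let $u$ be the shortest prefix of $\omega$ which consists of whole periods and has $\ell(u)\ge s$. By \eqref{eq:overshoot} there is an integer $C_2$ such that $\ell(u)\le s+C_2q$ with probability at least $\frac12$. Put $m'=m+C_2q$. Conditioning on $u$, we get
\[
H_{t+s,t+s+m'}(x\mid\cR)\ge\tfrac12H_{t,t+m}(x\mid\cR)-O(1).
\]
The first $\lceil L/(cr)\rceil$ periods determine $x$ to within $2^{-L}$, so
\[
H([x]_L\mid\cR)\le\lceil L/(cr)\rceil\, nH(p)+O(1).
\]
Summing the first inequality over $s=0,m',2m',\dots$ and comparing with the second, we find that $\frac12H_{t,t+m}(x\mid\cR)\le m'nH(p)/(cr)+O(1)$.
\end{proof}

\begin{proposition}\label{pro:decode}
Suppose that the system is tame and not linearisable. For every $\eps>0$ there is a $K$ such that
\[
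H(U\mid x,\cR)\le\eps n
\]
for all large $n$ in the sequence from the definition of tameness.
\end{proposition}

\begin{proof}
Write the first period as $uABC$, where $|u|=n$ and the words $A,B,C$ have length $q$. Put $y=x(\sigma^{n+2q}\omega)$, so that
\[
y\in\varphi_C(I),\qquad x=U\circ\varphi_{AB}(y).
\]
Let $\cR'$ be generated by $C$ and the revealed letters of the later periods. Then $u$, $A$, $B$ and the pair $(y,\cR')$ are independent. Write $\cU=\cU_n$. By \eqref{eq:ld} we may assume that $\|g'\|\ge2^{-C_1n}$ for all $g\in\cU$. We assume that $K>6C_0/(\gamma c)$, and we increase $K$ in Step~3.

\emph{Step 1. A tree on $\cU$.}
Call $A$ \emph{regular} if $\varphi_A(I)$ has distance at least $2^{-cq/2}$ from all the sets $Z_f$. By Lemma~\ref{lem:frostman}, this fails with probability $O(2^{3C_0n-\gamma cq/2})$. Let $G$ be the event that $A$ is regular and $\ell(AB)\le2C_1q$. Then $G\in\cR$, and $\Prob(G)\to1$ as $n\to\infty$.

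Let $A$ be regular and put $z_A=\varphi_A(0)$. Let $f=g-\tilde g$ with distinct $g,\tilde g\in\cU$. By \eqref{eq:tame} and analyticity, $f$ has no zero in $\varphi_A(I)$, and $\ln|f|$ varies there by at most $2^{C_0n-cq/2}\le2^{-cq/3}$.

For $j\ge0$, the \emph{clusters of level $j$} are the classes of the equivalence relation on $\cU$ generated by $|g(z_A)-\tilde g(z_A)|\le2^{-jq}$. They depend only on $A$ and are nested. There is one cluster of level $0$, and the clusters of large level are single maps. Let $j=j(g,\tilde g)$ be the last level at which $g$ and $\tilde g$ lie in the same cluster. Then
\[
2^{-(j+1)q}<|f(z_A)|\le\#\cU\cdot2^{-jq}\le2^{-(j-1)q}.
\]

Suppose that $G$ holds and that $g\circ\varphi_{AB}(y)=\tilde g\circ\varphi_{AB}(\tilde y)$ with $\tilde y\in\varphi_C(I)$. By the mean value theorem,
\[
f(\varphi_{AB}(y))=(\tilde g\circ\varphi_{AB})'(\zeta)\,(\tilde y-y)
\]
for some $\zeta\in\varphi_C(I)$. Both $\varphi_A(I)$ and $\varphi_C(I)$ have length at most $2^{-cq}$, so
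\begin{equation}\label{eq:shift}
\log|\tilde y-y|=\log\Bigl|\frac{f(z_A)}{\tilde g'(z_A)}\Bigr|-\log|\varphi_{AB}'(y)|+O(2^{-cq/3}).
\end{equation}
In particular, with $C_3=3C_1+2$ and $n$ large,
\begin{equation}\label{eq:size}
2^{-(j+1)q-1}\le|\tilde y-y|\le2^{-(j-C_3)q}.
\end{equation}

\emph{Step 2. Sparse sets that usually contain $y$.}
Put $s_j=(j-C_3)q$ and $t_j=(j+3)q$. Since $y=\varphi_C(x(\sigma^r\omega))$, Lemma~\ref{lem:window} gives $H_{s_j,t_j}(y\mid\cR')\le C_4n$ for all $j$, with $C_4$ independent of $K$. Fix $M\ge1$ with $C_4H(p)/M\le\eps/2$.

Let $\eta$ be the conditional law of $y$ given $\cR'$. For a dyadic interval $Q$ of length $2^{-t_j}$, let $\hat Q$ be the dyadic interval of length $2^{-s_j}$ containing it. Let $D_j$ be the union of those $Q$ for which $\eta(Q)>2^{-Mn}\eta(\hat Q)$. Each $\hat Q$ contains at most $2^{Mn}$ such intervals. By Markov's inequality,
\begin{equation}\label{eq:typical}
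\Prob(y\notin D_j)\le C_4/M\qquad\text{for every }j.
\end{equation}

\emph{Step 3. Wrong candidates miss these sets.}
Call $g\in\cU$ a \emph{candidate} if $x=g\circ\varphi_{AB}(y_g)$ for some $y_g\in\varphi_C(I)$. The point $y_g$ is unique. Call a candidate $g$ \emph{sound} if $G$ holds and $y_{\tilde g}\notin D_{j(g,\tilde g)}$ for every other candidate $\tilde g$. These notions depend only on $x$ and $\cR$. If $U\in\cU$, then $U$ is a candidate and $y_U=y$. We claim that, for large $K$, the map $U$ is sound with probability tending to one.

Fix $U\in\cU$, a regular $A$, the pair $(y,\cR')$ and a map $\tilde g\ne U$ in $\cU$. Then $j=j(U,\tilde g)$ and $D_j$ are fixed, and only $B$ is random. Suppose that $G$ holds and that $\tilde g$ is a candidate with $y_{\tilde g}\in D_j$. By the upper bound in \eqref{eq:size}, $y_{\tilde g}$ lies in one of at most $3\cdot2^{Mn}$ fixed intervals of length $2^{-t_j}$. By the lower bound, we need only consider those on which $\log|\cdot-y|$ varies by $O(2^{-2q})$. So by \eqref{eq:shift}, $\log|\varphi_{AB}'(y)|$ lies in one of at most $3\cdot2^{Mn}$ intervals of length $2^{-cq/4}$ that do not depend on $B$.

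By Lemma~\ref{lem:spread}, this has probability at most $3\cdot2^{Mn-\kappa q}$. Summing over $\tilde g$ gives $3\cdot2^{(C_0+M)n-\kappa q}$. The claim follows if $K>(C_0+M)/\kappa$.

\emph{Step 4. The entropy bound.}
Let $w_j(g)$ be the probability, under the law of $U$, of the cluster of level $j$ containing $g$. Put
\[
\pi(g)=\prod_{j\,:\,y_g\notin D_j}\frac{w_{j+1}(g)}{w_j(g)}
\]
if $g$ is sound, and $\pi(g)=0$ otherwise. We claim that $\sum_g\pi(g)\le1$.

For a cluster $E$ of level $i$, let $\Sigma(E)$ be the sum over the sound $g\in E$ of the same product restricted to $j\ge i$. We show that $\Sigma(E)\le1$ by downward induction on $i$. This is clear if $E$ is a single map. If all sound maps of $E$ lie in one cluster $E'$ of level $i+1$, then $\Sigma(E)\le\Sigma(E')$. Otherwise, every sound $g\in E$ has a sound partner $\tilde g$ with $j(g,\tilde g)=i$, and the soundness of $\tilde g$ gives $y_g\notin D_i$. So every term contains the factor with index $i$, and $\Sigma(E)$ is a convex combination of the numbers $\Sigma(E')$. This proves the claim.

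Let $w(g)$ be the probability that $U$ equals $g$. Then $\frac12(\pi+w)$ is a sub-probability vector determined by $x$ and $\cR$. By Gibbs' inequality,
\[
H(U\mid x,\cR)\le1+\E\Bigl(\mathbf 1_{\{U\text{ sound}\}}\log\frac1{\pi(U)}\Bigr)+\E\Bigl(\mathbf 1_{\{U\text{ not sound}\}}\log\frac1{w(U)}\Bigr).
\]
The last term is $o(n)$ by Step~3, because $w(U)\ge p_u$ and the variables $\frac1n\log(1/p_u)$ are uniformly integrable. The middle term is at most the expectation of
\[
\sum_j\mathbf 1_{\{y\notin D_j\}}\log\frac{w_j(U)}{w_{j+1}(U)}
\]
over the event that $A$ is regular and $U\in\cU$. The events $\{y\notin D_j\}$ are independent of $(U,A)$, and the logarithms sum to at most $\log(1/w(U))$. By \eqref{eq:typical}, the middle term is at most $(C_4/M)H(U)\le\eps n/2$.
\end{proof}

\begin{proposition}\label{pro:reveal}
Suppose that $\alpha<1$, and let $K$ and $\eps>0$ be given. Then for all large $n$,
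\[
\limsup_{L\to\infty}\frac1LH([x]_L\mid\cR)\le\alpha\,\frac nr+3\eps .
\]
\end{proposition}

\begin{proof}
Take $\delta$ from Lemma~\ref{lem:growth}. Let $m$ be a large integer, to be chosen independently of $n$, and put $d=\lceil m/c\rceil$. We assume that $n>2d$.

Let $k_i=(i-1)r+n+d$. Let $S_i$ consist of the sign of $\varphi_{\omega|k_i}'$ and the integer $\lfloor2^m\log|\varphi_{\omega|k_i}'(0)|\rfloor$. Put $S=(S_i)_{i\le L/(cr)+2}$. Consecutive integers in $S$ differ by $O(2^mr)$ on average, so
\begin{equation}\label{eq:side}
H(S)=O\bigl((L/r+1)(m+\log r)\bigr).
\end{equation}
Call a position $k$ \emph{interior} if $k_i\le k\le ir-d$ for some $i$. For such $k$, the variable $S_i$ and the revealed letters $\omega_{k_i-d+1},\dots,\omega_k$ determine $\varphi_{\omega|k}'$ on $I$ up to a factor $1+O(2^{-m})$. Indeed, the earlier letters act on an interval of length at most $2^{-m}$, on which their derivative is constant up to such a factor.

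Fix an integer $0\le t<L$. Let $u$ be the shortest prefix of $\omega$ with $\ell(u)\ge t$, and let $E_t$ be the event that $|u|$ is interior. Put $b=\varphi_u(0)$ and $F=2^t(\varphi_u-b)$. Then
\[
x=b+2^{-t}F(x'),\qquad \|F'\|=2^{t-\ell(u)}\le1,
\]
where $x'=x(\sigma^{|u|}\omega)$ has law $\nu$ and is independent of $u$.

Let $\mathcal P$ be the partition of $E_t$ according to $|u|$, the corresponding $S_i$, the letters $\omega_{k_i-d+1},\dots,\omega_{|u|}$ and $[b]_t$. Its atoms are determined by $u$. On an atom $P$, the map $F$ is within $O(2^{-m})$ of a fixed map $F_P$, and $[x]_t$ takes $O(1)$ values. Hence
\[
H_{t,t+m}(x\mid P)=H\bigl([2^tb+F_P(x')]_m\bigm|P\bigr)+O(1).
\]
Let $\mathcal P^*$ be the set of atoms with $H([b]_{t+m}\mid P)\ge\eps m$. Adding an independent variable decreases entropy by at most $O(1)$, so Lemma~\ref{lem:growth} gives
\begin{equation}\label{eq:atom}
H_{t,t+m}(x\mid P)\ge H([x]_m)-\E(\ell(u)-t\mid P)+\delta m\mathbf 1_{\{P\in\mathcal P^*\}}-O(1).
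\end{equation}
By conditioning on $u$, we see that \eqref{eq:atom} also holds for $P=E_t^c$, without the term containing $\delta$.

By Lemma~\ref{lem:alpha}, the weighted average of the left-hand sides of \eqref{eq:atom} is at most $\alpha m+O(1)$, while $H([x]_m)=\alpha m+o(m)$. Using \eqref{eq:overshoot}, we conclude that the atoms in $\mathcal P^*$ have total probability $o(1)$, and therefore that
\begin{align}
\sum_{P\in\mathcal P}\Prob(P)H([b]_{t+m}\mid P)&\le\eps m+o(m),\label{eq:inside}\\
\Prob(E_t^c)\,H_{t,t+m}(x\mid E_t^c)&\le\alpha m\,\Prob(E_t^c)+o(m).\label{eq:outside}
\end{align}
Here the errors refer to $m\to\infty$ and are uniform in $t$ and $n$.

Now condition on $\cR$ and $S$. They determine $\ell(\omega|k)$ up to $O(1)$ at all relevant interior positions, and $\ell(\omega|k)$ increases by at least $c$ with each letter. So it costs only $O(1)$ in entropy to learn whether $E_t$ holds and, if it does, the value of $|u|$. On $E_t$ we then know $F(x')$ up to $O(2^{-m})$, since the $d$ letters following $u$ are revealed. So $[x]_s$ and $[b]_s$ determine each other up to $O(1)$ possibilities, for $s=t$ and $s=t+m$. Once $[b]_t$ is known, so is the atom of $\mathcal P$. By \eqref{eq:inside} and \eqref{eq:outside}, we can fix $m$ so large that
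\begin{equation}\label{eq:onewindow}
H_{t,t+m}(x\mid\cR,S)\le\alpha m\,\Prob(E_t^c)+2\eps m .
\end{equation}

We sum \eqref{eq:onewindow} over the multiples $t<L$ of $m$. The non-interior positions form one stretch of at most $n+2d$ letters per period. A stretch carrying the word $v$ accounts for at most $(\ell(v)+O(1))/m+1$ values of $t$. Almost surely, $(1+o(1))L/(\chi r)$ periods are involved. By the law of large numbers and Fatou's lemma,
\[
\limsup_{L\to\infty}\frac mL\sum_t\Prob(E_t^c)\le\frac{n+O(m)}r .
\]
Together with \eqref{eq:side}, this bounds the upper limit in the proposition by $\alpha n/r+2\eps+O((m+\log r)/r)$. The last term tends to zero as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}]
Let $\eps>0$. Outside an event of probability $o(1)$, the map $\varphi_{\omega|k}$ with $k=\lceil(1+\eps)L/\chi\rceil$ determines $x$ to within $2^{-L}$. Hence $\alpha\le\min\{1,h/\chi\}$.

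Suppose that $\alpha<1$. Take $K$ and a large $n$ as in Proposition~\ref{pro:decode}. By martingale convergence there is a $d$ with $H(U\mid[x]_d,\cR)\le\eps n+1$. Since $H(U)\ge hn$, the conditional mutual information satisfies
\[
\mathcal I(U;[x]_d\mid\cR)\ge(h-\eps)n-1 .
\]
By the chain rule,
\[
H([x]_L\mid\cR)\ge\sum_{i\ge1}\mathcal I\bigl(U_i;[x]_L\bigm|U_1,\dots,U_{i-1},\cR\bigr).
\]
The conditioning in term $i$ determines the map $\varphi_{\omega|(i-1)r}$. If $\ell(\omega|(i-1)r)\le L-d$, then $[x]_L$ determines $[x(\sigma^{(i-1)r}\omega)]_d$ up to $O(1)$ possibilities. This event is independent of the letters from period $i$ on. So term $i$ is at least its probability times $(h-\eps)n-O(1)$. These probabilities sum to at least $(1-o(1))L/(\chi r)$, and hence
\[
\liminf_{L\to\infty}\frac1LH([x]_L\mid\cR)\ge\frac{(h-\eps)n-O(1)}{\chi r}.
\]
The ratio $n/r=1/(3K+1)$ does not depend on $n$. Letting $n\to\infty$ and using Proposition~\ref{pro:reveal} with an arbitrarily small error, we get $h-\eps\le\alpha\chi$. Since $\eps$ was arbitrary, $\alpha\ge h/\chi$.
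\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:ifs}]
The measure $\nu$ is exact dimensional by \cite{FH}. If the system is not linearisable, we apply Lemma~\ref{lem:tame} and Theorem~\ref{the:main}. Otherwise $\nu$ is a diffeomorphic image of a self-similar measure with the same $h$ and $\chi$. By \cite{O,KK}, every self-similar measure of a finite system on the line has dimension $\min\{1,h/\chi\}$.

For the attractor, the upper bound comes from the covers by the intervals $\varphi_u(I)$. For the lower bound, consider the system $(\varphi_u)_{|u|=n}$ with weights proportional to $\|\varphi_u'\|^s$. By submultiplicativity, $\sum_{|u|=n}\|\varphi_u'\|^s\ge1$. So this system has entropy at least $s\,\E\,\ell(u)$, and its Lyapunov exponent is $\E\,\ell(u)+O(1)$. Its measure therefore has dimension at least $\min\{1,s\}-O(1/n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:furstenberg}]
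Let the matrices act as M\"obius maps, and let $\omega=g_1g_2\cdots$ denote the sequence of increments. We use the following classical facts, see \cite{BL}. We have $\frac1m\log\|G_m\|\to\chi_1>0$ almost surely, and the semigroup generated by the support contains a hyperbolic element. The measure $\nu_1$ has no atoms. The points $G_m(i)$ converge almost surely to a boundary point with law $\nu_1$, and $G_m(\xi)$ converges in law to $\nu_1$ for every boundary point $\xi$. Finally, Le Page's estimate for the inverse walk gives $\theta,\theta'\in(0,1)$ with
\begin{equation}\label{eq:lepage}
\E\,\dist\bigl(G_m^{-1}\xi,G_m^{-1}\xi'\bigr)^{\theta'}=O(\theta^m)
\end{equation}
for all boundary points $\xi,\xi'$, in the angular metric. By \cite{HS}, $\nu_1$ is exact dimensional and $\dim\nu_1\le h_1/(2\chi_1)$. For the lower bound we pass to a countable system, using regeneration times in the manner of \cite{SZ}.

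After a conjugation, the semigroup contains a map $s(z)=\lambda z$ with $0<\lambda<1$. Choose $R>1$ so large that the event
\[
E=\{\,|G_m(i)|<R\text{ for all }m\ge0\,\}
\]
has positive probability. Call a M\"obius map \emph{good} if it sends the disc $|z|<4R$ into the disc $|z|<R$. A good map $g$ sends $[-R,R]$ into itself. On $|z|<2R$ it satisfies $|g'|\le\frac13$, by the Schwarz--Pick lemma, and $|g''/g'|\le1/R$. Moreover, $|g'|\asymp\|g\|^{-2}$ there, where $\|g\|$ is the matrix norm.

Read $\omega$ by the following procedure, which is aborted as soon as $|G_m(i)|\ge R$. Wait for the first time $k\ge1$ at which $G_k$ is good, and then test whether $\sigma^k\omega\in E$. If the test fails, this is seen at a finite time. We then wait for the next good time and test again. Let $\tau$ be the starting time of the successful test.

The waiting times have uniformly exponential tails. Indeed, the orbit of $0$ under the semigroup is infinite, so the semigroup contains three elements $v_j=u_js^N$ for which the arcs $v_j([-4R,4R])$ are disjoint. For any $g$, one of the arcs $gv_j([-4R,4R])$ avoids $\pm R$. Then either $gv_j$ is good or $|gv_j(i)|\ge R$. So a waiting period ends within a bounded number of steps with probability bounded from below.

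Failed tests also have exponential tails. If $|G_{m-1}(i)|<R\le|G_m(i)|$, then the geodesic joining $G_m^{-1}(-R)$ and $G_m^{-1}(R)$ passes within bounded distance of $i$. Its endpoints are then a definite distance apart, which has probability $O(\theta^m)$ by \eqref{eq:lepage}. Each test succeeds with probability $\Prob(E)$. It follows that on $E$, the time $\tau$ is almost surely finite and has an exponential moment.

Let $\mathcal W$ be the set of words $w$ such that the procedure, on reading $w$, is not aborted and starts a test at time $|w|$. Let $g_w$ be the product of the letters of $w$, and $p_w$ the product of their probabilities. Since $g_w$ is good,
\[
E\cap\{\omega|\tau=w\}=\{\omega\text{ begins with }w\}\cap\{\sigma^{|w|}\omega\in E\}.
\]
So, given $E$, the sequence $\omega$ is a concatenation of independent words from $\mathcal W$ with probabilities $p_w$. After rescaling $[-R,R]$ to $I$, the maps $g_w$ form a system. Its measure $\nu$ is the law of $\lim G_m(i)$ given $E$. Thus $\nu\ll\nu_1$, which also shows that there is no common fixed point in $I$, and $\alpha=\dim\nu_1$. The system is tame by Lemma~\ref{lem:tame}.

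An analytic map that linearises $g_w$ is a M\"obius map with its pole at the repelling fixed point of $g_w$. So if the system were linearisable, all $g_w$ would fix one boundary point $\xi$. On $E$ we would then have $G_m(\xi)=\xi$ for a set of $m$ of positive density. This contradicts $\Prob(G_m(\xi)=\xi)\to0$. Hence Theorem~\ref{the:main} applies.

Let $\bar\tau=\sum p_w|w|$, and let $\tau_j$ be the total length of the first $j$ words. Then $\tau_j/j\to\bar\tau$ on $E$, so $\chi=2\chi_1\bar\tau$. By the Shannon theorem for random walks \cite{KV}, almost surely the value taken by $G_m$ has probability $2^{-(h_1+o(1))m}$. So, given $E$ and outside an event of probability $o(1)$, the map $G_{\tau_j}$ takes each value with probability at most $2^{-(h_1\bar\tau-o(1))j}$. Hence $h\ge h_1\bar\tau$, and $\dim\nu_1=\min\{1,h/\chi\}\ge\min\{1,h_1/(2\chi_1)\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:srb}]
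Let $(d_k)$ be the limit of the $\beta$-expansions of $y$ as $y$ increases to $1$, see \cite{P}. Then $d_1=1$, infinitely many $d_k$ are equal to $1$, and $\sum_kd_k\beta^{-k}=1$. Moreover, $\sum_{i>j}d_i\beta^{j-i}\le1$ for all $j$.

Below, $k$ runs over the indices with $d_k=1$. The intervals
\[
Y_k=\Bigl[\sum_{i<k}d_i\beta^{-i},\ \sum_{i\le k}d_i\beta^{-i}\Bigr)
\]
partition $[0,1)$. On $Y_k$ the first $k$ digits are $d_1\cdots d_{k-1}0$, and the $k$th iterate of the $\beta$-transformation maps $Y_k$ affinely onto $[0,1)$. On $I\times Y_k$, the first coordinate of $T^k$ is
\[
\Phi_k=\varphi_0\circ\varphi_{d_{k-1}}\circ\dots\circ\varphi_{d_1}.
\]
The maps $\Phi_k$ with weights $\beta^{-k}$ form a system, which is tame by Lemma~\ref{lem:tame}. Its first two maps are $\varphi_0$ and $\varphi_0^{k-1}\circ\varphi_1$, for some $k\ge2$. So it has no common fixed point and is not linearisable. It has no exact overlaps, since no word $d_1\cdots d_{k-1}0$ is a prefix of another.

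Let $\nu$ be its measure, let $\mathcal L$ be Lebesgue measure on $[0,1)$, and put $\bar k=\sum k\beta^{-k}$. The map that equals $T^k$ on $I\times Y_k$ preserves $\nu\times\mathcal L$. Hence
\begin{equation}\label{eq:tower}
\srb=\frac1{\bar k}\sum_k\sum_{j=0}^{k-1}T^j_*\bigl(\nu\times\mathcal L|_{Y_k}\bigr),
\end{equation}
because the right-hand side is an invariant probability measure with absolutely continuous second marginal. By \eqref{eq:tower} and the chain rule, $\chi=\bar k\chi_s$. Also $h=H(p)=\bar k\log\beta$.

The first marginal of $\srb$ is the image under the coding map of an ergodic measure, namely the law of the past digits. So it is exact dimensional by \cite{FH}. By \eqref{eq:tower}, $\nu$ is absolutely continuous with respect to it. Theorem~\ref{the:main} therefore gives $\dim\nu=\min\{1,\log\beta/\chi_s\}$. Each term of \eqref{eq:tower} is the product of a diffeomorphic image of $\nu$ and a multiple of Lebesgue measure on an interval, so it has exact dimension $1+\dim\nu$. By the differentiation theorem for measures, the same holds for the sum.
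\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quadratic}]
The two maps send $I$ into $I$, have derivatives in $[\lambda-\tau,\lambda+\tau]\subset(0,1)$, and fix $0$ and $1$ respectively. An analytic map that linearises $\varphi_0$ is affine, so the system is not linearisable.

Suppose that there is an exact overlap. After cancelling a common prefix and comparing degrees, we get $\lambda^j\varphi_1(f)=\varphi_1(g)$ for some $j\ge1$ and non-constant polynomials $f$ and $g$. Write $\varphi_1(x)=v-\tau(x-x_0)^2$, where $v\ge\varphi_1(1)=1$. Then
\[
(g-x_0)^2-\lambda^j(f-x_0)^2=v(1-\lambda^j)/\tau\ne0 .
\]
The left-hand side is the product of the polynomials $(g-x_0)\pm\lambda^{j/2}(f-x_0)$. Both must be constant, so $f$ and $g$ are constant, which is a contradiction. Thus Theorem~\ref{the:srb} applies. The last statement follows from $\chi_s\le-\log(\lambda-\tau)$.
\end{proof}

\end{document}
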